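\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Eq}{\mathcal{E}}
\newcommand{\Lam}{\mathbf{L}}
\newcommand{\me}{\mathbf{e}}
\newcommand{\s}{\mathsf{s}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Diff}{\mathrm{Diff}^1}
\newcommand{\dv}{\operatorname{div}}

\title{Random earthquakes of the disk and the Schwarzian measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study earthquakes of the hyperbolic disk along random laminations. We shear the disk along Aldous' Brownian triangulation, by $\sigma$ times the length measure of the dual Brownian tree, and prove that the boundary map is distributed exactly according to the Schwarzian measure with parameter $\sigma$. This is the measure on circle diffeomorphisms that arises in Jackiw--Teitelboim gravity. The correspondence is one-to-one, so that the Schwarzian field theory is encoded, at every temperature, by one Brownian excursion. We obtain the same identity for cones, cusps and funnels. As a consequence, earthquakes along large uniform triangulations and finite-variance Boltzmann dissections converge to the Schwarzian measure, while heavy-tailed dissections lead to new random diffeomorphisms. Finally, we show that the Brownian triangulation is the set along which the convex envelope of an explicit Gaussian series is bent.
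\end{abstract}

\section*{Introduction}

In this article we study earthquakes along random laminations. A \emph{lamination} is a closed subset of the unit disk made of noncrossing chords, which we view as geodesics in the Klein model of the hyperbolic plane. Given a transverse measure on a lamination, one may cut the disk along the chords and slide the pieces to the left by the amounts that the measure prescribes. This operation is an \emph{earthquake}. Thurston \cite{Thu} proved that every orientation-preserving homeomorphism of the circle is the boundary map of an earthquake, along a unique measured lamination. Measured laminations are therefore coordinates for circle homeomorphisms, modulo the group $G=\mathrm{PSL}(2,\R)$ of M\"obius maps. These coordinates are nonlinear and nonlocal, and they are rarely explicit (see \cite{GHL,McM}).

Random laminations first appeared as limits of random triangulations. Aldous \cite{Ald94a,Ald94b} showed that a uniform triangulation of the regular $n$-gon converges to the \emph{Brownian triangulation} $\Lam(\me)$, which is coded by the normalized Brownian excursion $\me$. Kortchemski \cite{Kor14} proved that Boltzmann dissections have the same limit when their weights have finite variance, and that they converge to the \emph{stable laminations} when the weights have heavy tails. All these laminations are dual to random real trees, and the length measure of the tree is a canonical transverse measure. One may thus ask which random homeomorphisms they encode.

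We shall see that the answer for the Brownian triangulation is an object that was introduced for quite different reasons. Identify the circle with $\T=\R/\mathbb{Z}$. The \emph{Schwarzian measure} $\M_\sigma$ is the probability measure on $\Diff(\T)/G$ formally given by
\[
\M_\sigma(d\phi)\ \propto\ \exp\Big(\frac1{\sigma^2}\int_\T \mathrm{Sch}(\tan\pi\phi)(t)\,dt\Big)\prod_{t\in\T}\frac{d\phi(t)}{\phi'(t)},
\]
where $\mathrm{Sch}$ is the Schwarzian derivative and $\sigma^2$ plays the role of an inverse temperature. In physics it describes the boundary of Jackiw--Teitelboim gravity and the low-energy sector of the Sachdev--Ye--Kitaev model \cite{MS,SW}. It was constructed by Bauerschmidt, Losev and Wildemann \cite{BLW}, following Belokurov and Shavgulidze \cite{BS}. One reweights the exponential of a Brownian bridge by a non-integrable density, and then divides out the noncompact group $G$. No tree or lamination is visible in this construction.

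Write $\Eq(h)$ for the boundary map, modulo $G$, of the earthquake along the measured lamination coded by an excursion $h$. Our main result, Theorem \ref{thm:main}, states that for every $\sigma>0$,
\begin{equation}\label{eq:intro}
\Eq(\sigma\me)\quad\text{is distributed according to}\quad \M_\sigma .
\end{equation}
This is an exact identity, and no limit in $\sigma$ is taken. By Thurston's theorem it can be inverted. The earthquake lamination of a Schwarzian diffeomorphism is a Brownian triangulation, its dual tree is a Brownian continuum random tree, and this tree, with its cyclic order and mass measure, determines the diffeomorphism. Moreover, all temperatures lie on a single earthquake path. One may compare \eqref{eq:intro} with the mating of trees \cite{DMS}, which encodes Liouville quantum gravity by two Brownian trees. Here one tree encodes the boundary of Jackiw--Teitelboim gravity.

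The Schwarzian measure is the endpoint of a family of measures on Virasoro orbits, which correspond to a disk with a cone point, a cusp or a geodesic boundary. Theorem \ref{thm:orbits} gives the analog of \eqref{eq:intro} for this whole family. The case of the cusp can be stated without any geometry. For $t\in(0,1)$ and $\ell<\sigma\me(t)$, let $(a_\ell,b_\ell)$ be the excursion interval of $\sigma\me$ above level $\ell$ that contains $t$. Solve
\[
\frac{dy}{d\ell}=-\frac{(y-a_\ell)(b_\ell-y)}{b_\ell-a_\ell},\qquad y(\sigma\me(t))=t,
\]
down to level $0$, and put $E(t)=y(0)$. Then $E$ is a diffeomorphism and, after a uniform cyclic shift, the increments of $\log E'$ are those of $\sigma$ times a Brownian bridge.

We derive two consequences. First, take a uniform triangulation of the regular ideal $n$-gon and shear each diagonal by $\sigma/\sqrt{8n}$. Theorem \ref{thm:diss} shows that the resulting map converges in distribution to $\M_\sigma$. The same holds, with another normalization, for all Boltzmann dissections in the Brownian universality class. For dissections in the domain of attraction of index $\theta\in(1,2)$ we obtain a limit of class $C^{1+\beta}$ for all $\beta<1-1/\theta$, whose earthquake lamination is the stable lamination. We do not know a second description of its law. Next, by letting $\sigma\to0$, we find a construction of Aldous' triangulation that involves no excursion and no root. By Theorem \ref{thm:gauss}, it is the set along which the convex envelope of
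\begin{equation}\label{eq:series}
f(t)=\sum_{k\ge2}\frac{N_k\cos 2\pi kt+N_k'\sin 2\pi kt}{k\sqrt{k^2-1}}
\end{equation}
is bent, where the $N_k,N_k'$ are independent standard Gaussian variables.

Let us describe the proof and the ideas that it borrows. We approximate a diffeomorphism by a polygonal map whose logarithmic slopes form a random walk bridge with exponential steps. By a cyclic shift, as in Vervaat's transformation \cite{Ver}, we may assume that the map lies above the diagonal. The main new ingredient is a vector field on the set of such maps. It approximates a shear, it is exactly tangent to the constraints on the steps, and its divergence cancels the variation of the Schwarzian weight up to a constant. Running this field backward, the map touches the diagonal after an almost exponential time and splits into two almost independent maps. Iterating produces a Markov branching tree, which converges to the Brownian tree by results of Bertoin \cite{Ber12} and Haas and Miermont \cite{HM}. This yields an inequality between two measures. The partition function computed in \cite{BLW} shows that they have the same mass.

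The closest earlier results that we know concern the linear problem. Bertoin \cite{Ber00} proved that sticky particles with Brownian initial velocity merge as an additive coalescent, and the genealogy of the standard additive coalescent is a Brownian tree \cite{Ber12,BM}. Since sticky particles are described by convex envelopes, these results are a counterpart on the line of Theorem \ref{thm:gauss}, and they suggested our discrete model. The description of infinitesimal earthquakes by convex envelopes can be found in \cite{Diaf}. We were also guided by the fact that shears are volume-preserving coordinates on Teichm\"uller space, which underlies Mirzakhani's work \cite{Mir}. In another direction, Chen and Miermont \cite{CM} obtained the Brownian tree as a limit of long Brownian loops in hyperbolic space.

The paper is organized as follows. Section \ref{sec:disc} contains the discrete estimates. In Section \ref{sec:cont} we define the earthquake coded by a function and recall the Schwarzian measure. In Section \ref{sec:main} we prove \eqref{eq:intro}. Section \ref{sec:diss} deals with random dissections, and Section \ref{sec:gauss} with the series \eqref{eq:series}.

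Throughout this work, $t\in\T$ is identified with $e^{2\mathrm{i}\pi t}$, and $\me$ is the normalized excursion of standard Brownian motion. An increasing homeomorphism $\phi$ of $[0,1]$ is extended to $\R$ by $\phi(t+1)=\phi(t)+1$, and its cyclic shifts are $\phi^{[\tau]}(t)=\phi(t+\tau)-\phi(\tau)$.

\section{The discrete setting: Polygonal maps and trees}\label{sec:disc}

\subsection{Shears}

Let $\alpha\in[0,\pi]\cup\mathrm{i}\R_+$, and put
\[
\s(x)=\frac{\sin\alpha x}{\alpha},\qquad r(x)=\frac{\s(x)}x,
\]
with $\s(x)=x$ if $\alpha=0$. The value $\alpha=\pi$ corresponds to the disk. The values $0<\alpha<\pi$, $\alpha=0$ and $\alpha^2<0$ correspond to a cone of angle $2\alpha$, a cusp and a funnel.

Let $I=(a,b)$ be an arc of $\T$, of length less than $1$ if $\alpha=\pi$. We set
\[
\widehat V_I(t)=\frac{\s(t-a)\,\s(b-t)}{\s(b-a)},\qquad t\in\R,
\]
and we let $V_I$ be the function on $\T$ that equals $\widehat V_I$ on $I$ and vanishes elsewhere. The function $v=\widehat V_I$ satisfies $v'(t)=\s(a+b-2t)/\s(b-a)$. Hence
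\begin{equation}\label{eq:v}
v'(a)=1,\qquad v'(b)=-1,\qquad v''(a)=v''(b),\qquad v'''=-4\alpha^2v'.
\end{equation}
If $\alpha\ne\pi$, all the $V_I$ are Lipschitz with a constant $C_0$ depending only on $\alpha$. If the length of $I$ is bounded away from $1$, the constant can be chosen uniformly over $\alpha\in[0,\pi]$.

The flow of the vector field $V_I$ is called the \emph{shear} along $I$. If $y,y'\in I$ follow this flow, the derivative of $\log|\s(y-y')|$ is $(v'(y)+v'(y'))/2$. Consequently, for four points of $I$, the shear preserves the cross-ratio
\[
[y_1,y_2,y_3,y_4]_\alpha=\frac{\s(y_3-y_1)\,\s(y_4-y_2)}{\s(y_4-y_1)\,\s(y_3-y_2)} .
\]
When $\alpha=\pi$, the field $\widehat V_I$ is $1$-periodic and generates the hyperbolic translations with unit speed along the chord joining the ends of $I$. In that case,
\begin{equation}\label{eq:compl}
V_{(a,b)}-\widehat V_{(a,b)}=V_{(b,a+1)}.
\end{equation}

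In the rest of this section, $\sigma>0$ and $\alpha\neq\pi$ are fixed, $n$ is a large integer, and
\[
c=\sigma/\sqrt n .
\]

\subsection{Polygonal maps above the diagonal}

A \emph{configuration} of size $m\le n$ is a vector $g=(g_1,\dots,g_m)$ of positive numbers, called slopes, whose sum is $m$. We set $w_j=(g_1+\dots+g_j)/n$, and we denote by $\phi_g$ the homeomorphism of $[0,m/n]$ that interpolates linearly between the values $\phi_g(j/n)=w_j$. We write $g'g''$ for the concatenation of two configurations.

Put $x_i=\log(g_{i+1}/g_i)$, with $g_{m+1}=g_1$. The numbers $x_1,\dots,x_{m-1}$ identify the set of configurations with $\R^{m-1}$. Let $\nu_m$ be Lebesgue measure in these coordinates (a unit mass if $m=1$). We consider the sets
\[
\Sigma_m=\{x_i>-c\text{ for }1\le i\le m\},\qquad
\Omega_m=\{x_i>-c\text{ and }w_i>i/n\text{ for }1\le i<m\}.
\]

Let $\xi$ be $\sigma$ times a standard Brownian bridge. We denote by $\P_0$ the law of
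\begin{equation}\label{eq:MS}
\phi(t)=\int_0^te^{\xi(s)}ds\Big/\int_0^1e^{\xi(s)}ds .
\end{equation}
This is the Malliavin--Shavgulidze measure. It is invariant under cyclic shifts.

\begin{lem}\label{lem:poly}
\begin{enumerate}
\item[(i)] We have $\nu_m(\Omega_m)=Z_m:=c^{m-1}m^{m-1}/m!$. A uniform cyclic shift of a uniform element of $\Omega_m$ is uniform on $\Sigma_m$.
\item[(ii)] If $g$ is uniform on $\Omega_m$, then $\E[\max_i|\log g_i|^4]\le C\sigma^4(m/n)^2$ for a universal constant $C$.
\item[(iii)] If $g$ is uniform on $\Sigma_n$, then $(\phi_g,\phi_g')$ converges in distribution, for the uniform norm, to $(\phi,\phi')$ under $\P_0$.
\end{enumerate}
\end{lem}

\begin{proof}
On $\Omega_m$ we have $g_m\le1\le g_1$, so that $x_m\ge0$ and $\Omega_m\subset\Sigma_m$. Since $x_1+\dots+x_m=0$, the set $\Sigma_m$ is a simplex of volume $(cm)^{m-1}/(m-1)!$. Cyclic shifts preserve $\Sigma_m$ and $\nu_m$. For almost every $g$, the sequence $w_j-j/n$ has a unique minimum over a period, so that exactly one shift of $g$ belongs to $\Omega_m$. This gives (i).

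If $g$ is uniform on $\Sigma_m$, then
\[
\log(g_{j+1}/g_1)=cm\,(U_{(j)}-j/m),\qquad 1\le j<m,
\]
where the $U_{(j)}$ are the order statistics of $m-1$ uniform variables on $[0,1]$. Assertion (iii) follows from the convergence of the uniform quantile process. As the slopes have mean $1$, we have $\max|\log g_i|\le2cm\max|U_{(j)}-j/m|$, and (ii) follows from the Dvoretzky--Kiefer--Wolfowitz inequality.
\end{proof}

We introduce the discrete Schwarzian weight, which is additive under concatenation,
\[
S(g)=\frac{2\alpha^2}{\sigma^2n}\sum_{i}(g_i^2-1)=\frac{2\alpha^2}{\sigma^2n}\sum_{i}(g_i-1)^2,
\]
and the finite measures
\begin{equation}\label{eq:rho}
\rho_m(dg)=r(m/n)\,e^{S(g)}\,\ind_{\Omega_m}(g)\,\nu_m(dg)/Z_m .
\end{equation}
Our goal is to show that $\rho_m$ is approximately obtained by concatenating two smaller samples and applying a shear.

\subsection{A discrete shear}

Fix $\eta\in(0,1)$ and $K\geq1$. Let $\eta n<m\le n$, and put $b=m/n$ and $v=\widehat V_{(0,b)}$. In this subsection, the constants $C$ and the symbols $O(\cdot)$ depend only on $\alpha,\sigma,\eta,K$. Set
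\[
A=\coth(c/2)=2/c+O(n^{-1/2}),\qquad \kappa=\frac{A}{2n}=\frac{1}{\sigma\sqrt n}+O(n^{-3/2}),
\]
and
\[
\bar w_i=\frac{w_{i-1}+w_i}2,\qquad q_i=\bar w_i+\kappa g_i .
\]
We denote by $(\Phi_\ell)$ the flow on configurations of size $m$ defined by
\begin{equation}\label{eq:flow}
\frac{d}{d\ell}\log g_i=v'(q_i)-\frac1m\sum_kg_kv'(q_k).
\end{equation}
We use a dot for derivatives along this flow. In coordinates it reads $\dot x_i=v'(q_{i+1})-v'(q_i)$, which is a smooth bounded vector field on $\R^{m-1}$. The value of $\kappa$ has been chosen so that
\[
q_{i+1}-q_i=\frac{A+1}{2n}\,\big(g_{i+1}-e^{-c}g_i\big).
\]
Therefore $\dot x_i=0$ when $x_i=-c$, and \emph{the flow preserves each of the half-spaces $\{x_i>-c\}$, $1\le i<m$}.

For $1\le j<m$, let $\zeta_j$ be the logarithm of the mean of $g_1,\dots,g_j$ divided by the mean of $g_{j+1},\dots,g_m$. It has the sign of $w_j-j/n$, and it vanishes exactly when $g=g'g''$ with $g'$ of size $j$.

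\begin{lem}\label{lem:est}
The following holds for $n$ large enough, at every configuration whose slopes are at most $K$.
\begin{enumerate}
\item[(i)] We have $\frac d{d\ell}\log g_i=v'(\bar w_i)+O(n^{-1/2})$ and $\dot w_j=v(w_j)+O(n^{-1/2})$.
\item[(ii)] The divergence of the flow with respect to $\nu_m$ satisfies $\dv+\dot S=-2/c+O(n^{-1/2})$.
\item[(iii)] If $g=g'g''$ with $g'$ of size $j$, and $a=j/n$, then
\[
\dot\zeta_j=\frac{r(a)\,r(b-a)}{r(b)}\,e^{\delta(g',g'')},
\]
where $|\delta(g',g'')|\le Cn^{-1/2}$ and
\begin{equation}\label{eq:anti}
|\delta(g',g'')+\delta(g'',g')|\le Cn^{-1}+Cn^{-3/2}\min(j,m-j).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
The function $v$ and its first four derivatives are $O(1)$ on $[0,2]$, and this interval contains all the $q_i$. We will repeatedly use the midpoint rule: for smooth $F$,
\[
\frac{g_i}nF(\bar w_i)=\int_{w_{i-1}}^{w_i}F+\frac{g_i}{n}\,O(n^{-2}).
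\]
Since $\int_0^bv'=0$ and $q_i=\bar w_i+O(n^{-1/2})$, the last term of \eqref{eq:flow} is $O(n^{-1/2})$. This gives the first estimate in (i). The second one follows by multiplying by $g_i/n$ and summing over $i\le j$.

For (ii), write $g_i=me^{\xi_i}/\sum_ke^{\xi_k}$. The flow lifts to the vector field $\dot\xi_i=v'(q_i)$ on $\R^m$. This field is invariant under the addition of a constant to $\xi$, so it has the same divergence. We have $\partial g_k/\partial\xi_i=g_k(\ind_{k=i}-g_i/m)$, and $q_i$ is linear in $g$. Hence
\[
\dv=\sum_iv''(q_i)\frac{\partial q_i}{\partial\xi_i}=\sum_i\frac{g_i}n\,v''(q_i)\Big(\frac{A+1}2-\frac{q_i}b\Big).
\]
By \eqref{eq:v}, $\int_0^bv''=-2$ and $\int_0^btv''(t)\,dt=-b$. Taylor's formula then gives
\begin{align*}
\sum_i\frac{g_i}nv''(q_i)&=-2+\kappa\sum_i\frac{g_i^2}nv'''(\bar w_i)+O(n^{-1}),\\
\sum_i\frac{g_i}nv''(q_i)\frac{q_i}b&=-1+O(n^{-1/2}).
\end{align*}
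Since $\kappa(A+1)/2=\sigma^{-2}+O(n^{-1/2})$ and $v'''=-4\alpha^2v'$, we obtain
\[
\dv=-A-\frac{4\alpha^2}{\sigma^2}\sum_i\frac{g_i^2}nv'(\bar w_i)+O(n^{-1/2}).
\]
By (i), the middle term equals $-\dot S+O(n^{-1/2})$. This proves (ii).

In the setting of (iii), we have
\[
\dot\zeta_j=\frac1j\sum_{i\le j}g_iv'(q_i)-\frac1{m-j}\sum_{i>j}g_iv'(q_i).
\]
For a configuration $\tilde g$ of size $k$ with midpoints $\tilde w_i$, set $\Gamma(\tilde g,z)=\frac1k\sum_i\tilde g_i^2\,v''(z+\tilde w_i)$. Taylor's formula and the midpoint rule give
\[
\dot\zeta_j=\frac{v(a)}a+\frac{v(a)}{b-a}+\kappa\big(\Gamma(g',0)-\Gamma(g'',a)\big)+O(n^{-1}).
\]
The first two terms add up to $R:=r(a)r(b-a)/r(b)$. This number is bounded away from $0$ and $\infty$, and it is unchanged when $g'$ and $g''$ are exchanged. Therefore
\[
\delta(g',g'')=\frac\kappa R\big(\Gamma(g',0)-\Gamma(g'',a)\big)+O(n^{-1}),
\]
which is $O(n^{-1/2})$. To get \eqref{eq:anti}, we may assume that $a\le b-a$. Clearly $\Gamma(g'',a)-\Gamma(g'',0)=O(a)$. Also $\Gamma(g',0)-\Gamma(g',b-a)=O(a)$, because $v''(0)=v''(b)$. Adding the expressions for $\delta(g',g'')$ and $\delta(g'',g')$ completes the proof.
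\end{proof}

For $m\ge2$ and $1\le j<m$, put
\[
p_m(j)=\binom mj\frac{j^{j-1}(m-j)^{m-j-1}}{2(m-1)\,m^{m-2}} .
\]
By Abel's identity this is a probability distribution. It is symmetric under $j\mapsto m-j$, and
\begin{equation}\label{eq:Z}
\frac{Z_jZ_{m-j}}{Z_m}=\frac2c\Big(1-\frac1m\Big)p_m(j).
\end{equation}

\begin{prop}\label{prop:step}
Let $\lambda$ be an exponential variable with mean $c/2$. For $n$ large enough, $\eta n<m\le n$ and every measurable $F\ge0$,
\[
\int F\,d\rho_m\ge\sum_{j=1}^{m-1}p_m(j)\iint\E\Big[F\big(\Phi_\lambda(g'g'')\big)\,e^{\delta(g',g'')-C\lambda n^{-1/2}-Cn^{-1}}\,\ind_{\mathcal K}\Big]\rho_j(dg')\,\rho_{m-j}(dg''),
\]
where $\mathcal K$ is the event that all slopes of $\Phi_\ell(g'g'')$ are at most $K$ for $0\le\ell\le\lambda$.
\end{prop}

\begin{proof}
Consider the quadruples $(j,g',g'',\ell)$, with $g'\in\Omega_j$, $g''\in\Omega_{m-j}$ and $\ell>0$, such that the slopes remain at most $K$ along the trajectory of $g'g''$ up to time $\ell$. We claim that
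\[
(j,g',g'',\ell)\longmapsto\Phi_\ell(g'g'')
\]
maps this set injectively into $\Omega_m$.

At time $0$ we have $x_j=\log(g_1''/g_j')\ge0$. So $x_i>-c$ for all $i<m$, and these inequalities are preserved by the flow. At time $0$ we also have $\zeta_j=0$ and $\zeta_i>0$ for $i\ne j$. By Lemma \ref{lem:est}(iii), $\dot\zeta_i>0$ whenever $\zeta_i=0$. Hence all the $\zeta_i$ are positive at times in $(0,\ell]$, and the image belongs to $\Omega_m$. Moreover, $\ell$ is the first time at which the backward trajectory of the image reaches one of the sets $\{\zeta_i=0\}$, and this determines $j$, $g'$ and $g''$. The claim follows.

An arbitrary configuration is described by $\zeta_j$ and by its two parts $g',g''$, each normalized to have mean $1$. Since $x_j=\log(g''_1/g'_j)-\zeta_j$, we have $\nu_m=\nu_j\otimes\nu_{m-j}\otimes d\zeta_j$ in these coordinates. By Liouville's formula, the Jacobian of our map is $\dot\zeta_j\exp(\int_0^\ell\dv)$. Lemma \ref{lem:est} shows that its product with $r(b)e^{S(\Phi_\ell(g'g''))}$ is at least
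\[
r(a)e^{S(g')}\cdot r(b-a)e^{S(g'')}\cdot\exp\big(\delta(g',g'')-2\ell/c-C\ell n^{-1/2}\big).
\]
The result now follows from the change of variables formula, \eqref{eq:rho} and \eqref{eq:Z}.
\end{proof}

\subsection{Random binary trees}\label{sec:tree}

Let $\mathcal T_n$ be the random ordered binary tree with $n$ leaves that is defined recursively as follows. A vertex with $m\geq2$ descendant leaves gives $j$ of them to its left child with probability $p_m(j)$, and the two subtrees are conditionally independent. If the leaves descending from a vertex $u$ have ranks $i+1,\dots,i+m$, we put $m_u=m$ and $I_u=(i/n,(i+m)/n)$. Attach to the internal vertices independent exponential variables $\lambda_u$ with mean $c/2$, and set
\begin{equation}\label{eq:hn}
h_n=\sum_{u\text{ internal}}\lambda_u\ind_{I_u}.
\end{equation}
We say that $u$ is \emph{large} if $m_u>\eta n$. We denote by $N$ the number of large vertices, and by $m_u^-$ the number of leaves of the smaller child of $u$.

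\begin{lem}\label{lem:tree}
\begin{enumerate}
\item[(i)] The function $h_n$ converges in distribution to $\sigma\me$ for the uniform norm.
\item[(ii)] We have $\sum_{u\text{ large}}m_u^-\le n(1+\log_2(1/\eta))$ and $\E[N]=O(\sqrt n)$.
\end{enumerate}
\end{lem}

\begin{proof}
Once its order is forgotten, $\mathcal T_n$ is the cut-tree of a uniform Cayley tree. It is checked in \cite[proof of Lemma 1]{Ber12} that $(p_m)$ satisfies the hypothesis of the limit theorem of Haas and Miermont \cite{HM} for Markov branching trees. By that theorem, $n^{-1/2}\mathcal T_n$, equipped with the uniform measure on its leaves, converges to the tree coded by $2\me$ in the rooted Gromov--Hausdorff--Prokhorov sense.

Let $H_n(t)$ be the number of internal vertices $u$ such that $t\in I_u$. We deduce that $n^{-1/2}H_n\to2\me$ by an argument of Aldous \cite[Theorem 20]{Ald93}, which we recall. Choose $k$ leaves by means of uniform variables, with order statistics $U_{(1)}<\dots<U_{(k)}$. Both for $\mathcal T_n$ and for $\me$, the planar order of the subtree that they span with the root is uniform given this subtree. So the ordered subtrees converge. In particular, the heights $n^{-1/2}H_n(U_{(i)})$ and the rescaled distances between consecutive chosen leaves converge jointly to the corresponding quantities for $2\me$. A leaf lying between two consecutive chosen leaves branches off the path that joins them. The oscillation of $H_n$ on $[U_{(i)},U_{(i+1)}]$ is thus at most the length of this path, plus the maximal distance from a vertex to the spanned subtree, plus $O(1)$. The same holds on the two extreme intervals, with the root in place of a leaf. These bounds are $o(\sqrt n)$ in probability as $n\to\infty$ and then $k\to\infty$. Since $\max_i|U_{(i)}-i/k|\to0$, the convergence of $H_n$ follows.

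Given $\mathcal T_n$, each of the at most $2n+1$ values $h_n(t)$ is a sum of $H_n(t)$ independent exponential variables. Bernstein's inequality and a union bound show that $h_n-\frac c2H_n\to0$ uniformly, in probability. This proves (i).

A given leaf descends from the smaller child of at most $1+\log_2(1/\eta)$ large vertices, which gives the first bound in (ii). By Stirling's formula, $p_m(j)\ge c_0j^{-3/2}$ for $j\le m/2$ and some $c_0>0$. Hence the conditional mean of $m_u^-$ at a large vertex is at least a constant times $\sqrt{\eta n}$, and the second bound follows from the first.
\end{proof}

\section{The continuous setting: Construction of the earthquakes}\label{sec:cont}

\subsection{Earthquakes coded by functions}

Let $h:\T\to\R_+$ be bounded and lower semicontinuous. We assume that $h$ has a zero, and that it has at least two zeros if $\alpha=\pi$. For $\ell\ge0$, let $X_\ell$ be the sum of the $V_I$ over all connected components $I$ of $\{h>\ell\}$. These arcs are disjoint, so the fields $X_\ell$ are Lipschitz with a common constant $C_0$.

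\begin{defn}
For $t\in\T$, let $y_\ell(t)$ be the solution of
\[
\partial_\ell y_\ell(t)=-X_\ell(y_\ell(t)),\qquad y_\ell(t)=t\quad\text{for }\ell\ge\sup h .
\]
The \emph{earthquake coded by $h$} is the homeomorphism $E_h^\alpha(t)=y_0(t)$.
\end{defn}

Let $I_\ell(t)$ be the component of $\{h>\ell\}$ that contains $t$, which is empty if $\ell\ge h(t)$. The fields $X_{\ell'}$ with $\ell'\ge\ell$ vanish at the ends of $I_\ell(t)$, so that $y_\ell(t)\in I_\ell(t)$ for $\ell<h(t)$. Therefore
\begin{equation}\label{eq:spine}
\partial_\ell y_\ell(t)=-V_{I_\ell(t)}(y_\ell(t)).
\end{equation}
For instance, if $h=h_n$ is given by \eqref{eq:hn}, then $E^\alpha_h(t)$ is obtained by applying to $t$ the shears along the arcs $I_u$ that contain it, for durations $\lambda_u$, starting with the smallest arc.

Since shears preserve cross-ratios, \eqref{eq:spine} shows that if $t_1,\dots,t_4$ lie in the same component of $\{h>\eps\}$, then
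\begin{equation}\label{eq:cr}
\big[E_h^\alpha(t_1),\dots,E^\alpha_h(t_4)\big]_\alpha=\big[E^\alpha_{(h-\eps)_+}(t_1),\dots,E^\alpha_{(h-\eps)_+}(t_4)\big]_\alpha .
\end{equation}

\begin{lem}\label{lem:cont}
Suppose that $h_k\to h$ uniformly, where $h$ is continuous, and that $\alpha_k\to\alpha$. If $\alpha=\pi$, suppose also that all these functions vanish on a fixed nontrivial arc. Then $E^{\alpha_k}_{h_k}\to E^\alpha_h$ uniformly.
\end{lem}

\begin{proof}
Fix $t$, and put $\eps_k=\|h_k-h\|_\infty$. The component of $\{h_k>\ell\}$ containing $t$ lies between $I_{\ell+\eps_k}(t)$ and $I_{\ell-\eps_k}(t)$. By monotonicity, it converges to $I_\ell(t)$ for all but countably many $\ell$. The fields in \eqref{eq:spine} thus converge uniformly for almost every $\ell$, and they have a common Lipschitz constant. Gronwall's lemma gives pointwise convergence. The convergence is uniform since the maps are monotone and the limit is continuous.
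\end{proof}

\begin{prop}\label{prop:reg}
If $h$ is H\"older continuous with exponent $\beta\in(0,1)$, then $E_h^\alpha$ is a diffeomorphism of class $C^{1+\beta}$.
\end{prop}

\begin{proof}
Write $E=E_h^\alpha$. For nearby $s\neq t$,
\[
\log\frac{E(t)-E(s)}{t-s}=\int_0^\infty\frac{X_\ell(y_\ell(t))-X_\ell(y_\ell(s))}{y_\ell(t)-y_\ell(s)}\,d\ell .
\]
The integrand is bounded by $C_0$ and vanishes for $\ell\ge h(s)\vee h(t)$. Letting $s\to t$ gives
\[
\log E'(t)=\int_0^{h(t)}V'_{I_\ell(t)}(y_\ell(t))\,d\ell .
\]
We compare this expression at $s$ and at $t$. Let $\ell_0=\min_{[s,t]}h$. The levels $\ell>\ell_0$ contribute $O(|t-s|^\beta)$. For $\ell<\ell_0$, the arc $I=I_\ell(t)$ also contains $s$, and its length is at least a constant times $(\ell_0-\ell)^{1/\beta}$. We have $V_I''=O(1/|I|)$ on $I$ and $y_\ell(t)-y_\ell(s)=O(|t-s|)$. These levels therefore contribute at most a constant times
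\[
\int_0^\infty\min\big(1,|t-s|\,x^{-1/\beta}\big)\,dx=O(|t-s|^\beta).\qedhere
\]
\end{proof}

\subsection{The earthquake of an excursion}

In this subsection $\alpha=\pi$. An \emph{excursion} is a continuous function $h$ on $[0,1]$ that vanishes at $0$ and $1$ and is positive in between. It codes a real tree through the pseudo-distance
\[
d_h(s,t)=h(s)+h(t)-2\min_{[s\wedge t,\,s\vee t]}h .
\]
It also codes a lamination $\Lam(h)$, which is the closure of the union of the chords joining the ends of the arcs $I_\ell(t)$. The lamination $\Lam(\me)$ is the Brownian triangulation.

An excursion has only one zero on $\T$, so we first move the root. A \emph{base point} is a point $o\in(0,1)$ such that $d_h(o,o')=0$ for some $o'\ne o$. The function $h^o=d_h(o,\cdot)$ then has two zeros, and $E^\pi_{h^o}$ is well defined.

\begin{prop}\label{prop:base}
Let $o$ be a base point, and let $t_1,\dots,t_4$ lie in the same component of $\{h>\eps\}$, where $\eps>0$. Then the images of $t_1,\dots,t_4$ under $E^\pi_{h^o}$ and under $E^\pi_{(h-\eps)_+}$ have the same cross-ratio. In particular, the class of $E^\pi_{h^o}$ modulo post-composition by $G$ does not depend on $o$.
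\end{prop}

\begin{proof}
By \eqref{eq:cr} we may decrease $\eps$, so we assume that the component $J$ containing the $t_i$ also contains $o$. For $\eps\le\ell<h(o)$, the length of $I_\ell(o)$ is bounded away from $0$ and $1$. For $\eps\le\ell\le h(o)$, let $\gamma_\ell\in G$ be obtained by following the fields $\widehat V_{I_{\ell'}(o)}$ as $\ell'$ decreases from $\ell$ to $\eps$.

Take $t\in J$, and let $\ell_0$ be the minimum of $h$ between $o$ and $t$. Under both earthquakes, $t$ first follows the shears along the arcs $I_\ell(t)$ with $\ell>\ell_0$, and reaches the same point $y$. Then $E^\pi_{(h-\eps)_+}(t)=\gamma_{\ell_0}(y)$. For $h^o$, apart from countably many levels, the remaining arcs are the complements of the arcs $I_{\ell'}(o)$, taken as $\ell'$ increases from $\ell_0$ to $h(o)$. By \eqref{eq:compl}, the point then follows the fields $-\widehat V_{I_{\ell'}(o)}$. Hence $E^\pi_{h^o}(t)=\gamma_{h(o)}^{-1}\circ\gamma_{\ell_0}(y)$. We conclude that $E^\pi_{(h-\eps)_+}=\gamma_{h(o)}\circ E^\pi_{h^o}$ on $J$. The last assertion holds because cross-ratios determine a homeomorphism modulo $G$.
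\end{proof}

\begin{defn}
We denote by $\Eq(h)$ the class of $E^\pi_{h^o}$ modulo $G$.
\end{defn}

This is the usual construction of an earthquake as an ordered product of translations \cite{Thu,EM}. In other words, $\Eq(h)$ is the boundary map of the left earthquake along $\Lam(h)$, where the measure of a transverse geodesic arc is the corresponding distance in the tree. Note that $\Eq(h)$ depends only on $d_h$, and that the construction commutes with rotations of the circle.

We identify a class with its representative that fixes $1/4$, $1/2$ and $3/4$, and we use the topology of uniform convergence. By monotonicity, convergence to a class is equivalent to convergence of the cross-ratios of the images of points of $(0,1)$.

\subsection{The Schwarzian measure}

We use the following two results of Bauerschmidt, Losev and Wildemann \cite[Theorems 1, 3 and 4]{BLW}. Recall the law $\P_0$ from \eqref{eq:MS}.
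\begin{enumerate}
\item[(S1)] For every $\alpha^2<\pi^2$, the measure
\[
\P_\alpha(d\phi)=\frac{\sin\alpha}\alpha\exp\Big(\frac{2\alpha^2}{\sigma^2}\int_0^1(\phi'^2-1)\Big)\,\P_0(d\phi)
\]
has total mass $1$.
\item[(S2)] Let $\widetilde\M_\sigma$ be the law of $\Theta+\phi$, where $\phi$ has law $\P_0$ and $\Theta$ is uniform on $\T$ and independent of $\phi$, weighted by $\exp(2\pi^2\sigma^{-2}\int\phi'^2)$. This measure is invariant under post-composition by $G$. There are a probability measure $\M_\sigma$ on $\Diff(\T)/G$ and a Haar measure $d\gamma$ on $G$ such that, for $F\geq0$,
\[
\int F\,d\widetilde\M_\sigma=\int\M_\sigma(d\phi)\int_GF(\gamma\circ\phi)\,d\gamma .
\]
\end{enumerate}
The measures $\P_\alpha$ are the normalized orbital measures of \cite{BLW}, and $\M_\sigma$ is the normalized Schwarzian measure. The approximation of the latter by the former is also used in \cite{BS,BLW}. We include a proof of the form that we need.

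\begin{lem}\label{lem:limit}
As $\alpha\uparrow\pi$, the law under $\P_\alpha$ of the class of $\phi$ converges to $\M_\sigma$ in total variation.
\end{lem}

\begin{proof}
Put $\eps=2(\pi^2-\alpha^2)/\sigma^2$. By (S2), the density of this law with respect to $\M_\sigma$ is proportional to
\[
W_\eps(\phi)=\eps\int_G\exp\Big(-\eps\int_\T\big((\gamma\circ\phi)'\big)^2\Big)d\gamma .
\]
Write $\gamma^{-1}(0)=\varrho e^{2\mathrm{i}\pi\vartheta}$ and $Q=(1+\varrho^2)/(1-\varrho^2)$. On the circle, $\gamma'$ is the Poisson kernel of this point, and $\int\gamma'^2=Q$. Up to a constant factor, which we ignore, the image of Haar measure is the hyperbolic area $dQ\,d\vartheta$.

Let $k=\phi'\circ\phi^{-1}$, so that $\int_\T 1/k=1$. We have
\[
\int_\T\big((\gamma\circ\phi)'\big)^2=\int_\T\gamma'^2k=Q\,k_Q(\vartheta),
\]
where $k_Q$ is the convolution of $k$ with a probability kernel that concentrates at $0$ as $Q\to\infty$. Hence
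\[
W_\eps(\phi)=\int_\eps^\infty dx\int_\T d\vartheta\,\exp\big(-x\,k_{x/\eps}(\vartheta)\big).
\]
By Jensen's inequality, $W_\eps\le\int_\T1/k=1$. Since $k$ is continuous and positive, dominated convergence gives $W_\eps\to1$. The result follows.
\end{proof}

\section{The law of the Brownian earthquake}\label{sec:main}

We can now state our main result.

\begin{thm}\label{thm:main}
For every $\sigma>0$, the class $\Eq(\sigma\me)$ is distributed according to the Schwarzian measure $\M_\sigma$.
\end{thm}

\begin{cor}\label{cor:inverse}
\begin{enumerate}
\item[(i)] The map $\me\mapsto\Eq(\sigma\me)$ is an isomorphism of probability spaces between the normalized Brownian excursion and $\M_\sigma$.
\item[(ii)] Under $\M_\sigma$, the left earthquake lamination of $\phi$ is a Brownian triangulation. In particular, its complementary regions are ideal triangles, and its Hausdorff dimension is $3/2$.
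\item[(iii)] Multiplying the earthquake measure by $x>0$ maps $\M_\sigma$ onto $\M_{x\sigma}$.
\end{enumerate}
\end{cor}

\begin{proof}
By the uniqueness part of Thurston's theorem \cite{Thu}, the class $\Eq(h)$ determines $\Lam(h)$ and its transverse measure. It thus determines $d_h$, and hence $h=d_h(0,\cdot)$. So the measurable map $\Eq$ is injective, and the three assertions follow from Theorem \ref{thm:main}. The dimension of $\Lam(\me)$ is computed in \cite{Ald94a,LGP}.
\end{proof}

We will deduce Theorem \ref{thm:main} from the corresponding statement for the other orbits.

\begin{thm}\label{thm:orbits}
Let $\sigma>0$ and $\alpha^2<\pi^2$. If $U$ is uniform on $[0,1]$ and independent of $\me$, then $(E^\alpha_{\sigma\me})^{[U]}$ is distributed according to $\P_\alpha$.
\end{thm}

Since $E^\alpha_{\sigma\me}(t)>t$ on $(0,1)$, this means that $E^\alpha_{\sigma\me}$ has the law of a sample $\phi$ of $\P_\alpha$, shifted at the unique time where $\phi(t)-t$ is minimal.

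\subsection{Cones, cusps and funnels}

This subsection is devoted to the proof of Theorem \ref{thm:orbits}. Let $F_0\geq 0$ be a bounded Lipschitz function on $C([0,1])$, and put $F(\phi)=\int_0^1F_0(\phi^{[\tau]})\,d\tau$. Then $F$ is bounded, Lipschitz and invariant under cyclic shifts. It is enough to prove that
\begin{equation}\label{eq:goal}
\E\big[F(E^\alpha_{\sigma\me})\big]\le\int F\,d\P_\alpha .
\end{equation}
Indeed, the right-hand side equals $\int F_0\,d\P_\alpha$ by shift invariance. Since $\P_\alpha$ has mass $1$ by (S1), the same inequality for $\|F_0\|_\infty-F_0$ then gives equality.

We fix $D>0$ and set $K=\exp(2+C_0D)$. We also fix $\eta\in(0,1)$. We will let $n\to\infty$, then $\eta\to0$, and finally $D\to\infty$.

Consider the tree $\mathcal T_n$ and the variables $\lambda_u$ of Section \ref{sec:tree}. A vertex is called \emph{terminal} if it is not large but its parent is. We attach a configuration $g^u$ of size $m_u$ to each terminal or large vertex. At terminal vertices, the $g^u$ are conditionally independent and uniform on $\Omega_{m_u}$. If $u$ is large, with children $u'$ and $u''$, we set
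\[
g^u=\Phi_{\lambda_u}(g^{u'}g^{u''}).
\]
We write $g^*$ for the configuration at the root, and we introduce the event
\[
\mathcal A=\{\sup h_n\le D\}\cap\{|\log g_i^u|\le\eta^{1/8}\text{ for all terminal }u\text{ and all }i\}.
\]
The sizes of the terminal vertices are at most $\eta n$, and they add up to $n$. By Lemma \ref{lem:poly}(ii) and Markov's inequality, the second event fails with probability at most $C_1\eta^{1/2}$. Here and below, $C_1$ denotes constants that do not depend on $n$ or $\eta$.

\begin{lem}\label{lem:close}
For $n$ large enough, the following holds on $\mathcal A$. All the slopes that occur in the construction, including those along the flows, are at most $K$, and
\[
\|\phi_{g^*}-E^\alpha_{h_n}\|_\infty\le e^{C_0D}\eta+O(n^{-1/2}).
\]
\end{lem}

\begin{proof}
A given slope is only affected by the flows attached to the ancestors of its terminal vertex, and their total duration is at most $D$. By Lemma \ref{lem:est}(i), as long as all slopes are at most $K$, their logarithms increase at speed at most $C_0+O(n^{-1/2})$. These logarithms start below $1$. Proceeding from the terminal vertices to the root, we see that they never reach $2+C_0D=\log K$.

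Now let $t=j/n$, and view each $\phi_{g^u}$ as a map of $I_u$. The maps attached to terminal vertices move $t$ within the closure of a terminal interval. So do the shears of $E^\alpha_{h_n}$ that correspond to vertices which are not large. The two resulting points are therefore at distance at most $\eta$. Next, for each large $u$ with $t\in I_u$, from the smallest one to the root, the second point follows $V_{I_u}$ during time $\lambda_u$. By Lemma \ref{lem:est}(i), the first point follows $V_{I_u}+O(n^{-1/2})$ during the same time. Gronwall's lemma gives the bound at $t$. It extends to $[0,1]$ because both maps are $K$-Lipschitz.
\end{proof}

On $\mathcal A$, we may thus define $\delta_u=\delta(g^{u'},g^{u''})$ for every large $u$. With the constant $C$ of Proposition \ref{prop:step}, we put
\[
R_n=\sum_{u\text{ large}}\big(\delta_u-C\lambda_un^{-1/2}-Cn^{-1}\big),\qquad
R_n'=\sum_{u\text{ terminal}}\big(S(g^u)+\log r(m_u/n)\big).
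\]

\begin{lem}\label{lem:errors}
On $\mathcal A$ we have $|R'_n|\le C_1\eta^{1/4}$. Moreover, $\E[|R_n|\ind_{\mathcal A}]\to0$ as $n\to\infty$.
\end{lem}

\begin{proof}
The first bound follows from the expression of $S$ as a sum of terms $(g_i-1)^2$, and from $\log r(x)=O(x^2)$.

By Lemma \ref{lem:tree}(ii), the expected sum of the terms $C\lambda_un^{-1/2}+Cn^{-1}$ is $O(n^{-1/2})$. There are about $\sqrt n$ terms $\delta_u$, each of order $n^{-1/2}$, so for these we need some cancellation. Since $p_m$ is symmetric, the law of the construction is unchanged if we exchange the two subtrees of each large vertex according to independent fair coins. This operation affects neither $\mathcal A$, nor $N$, nor the numbers $m_u^-$. Condition on everything except the coins, and toss them in an order where children precede parents. When the coin of $u$ is tossed, the configurations of its two children are already known. So $|\delta_u|\le Cn^{-1/2}$ and, by \eqref{eq:anti}, the conditional mean of $\delta_u$ is at most $Cn^{-1}+Cn^{-3/2}m_u^-$ in absolute value. Orthogonality of martingale increments gives
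\[
\E\Big[\Big|\sum_{u\text{ large}}\delta_u\Big|\ind_{\mathcal A}\Big]\le C\Big(\frac{\E[N]}n\Big)^{1/2}+C\,\frac{\E[N]}n+Cn^{-3/2}\,\E\Big[\sum_{u\text{ large}}m_u^-\Big].
\]
This tends to $0$ by Lemma \ref{lem:tree}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orbits}]
We apply Proposition \ref{prop:step} at the root, and then recursively at every large vertex. At terminal vertices we use the definition \eqref{eq:rho} of $\rho_m$. By the first part of Lemma \ref{lem:close}, all the events $\mathcal K$ that appear are realized on $\mathcal A$. We get
\begin{equation}\label{eq:key}
\int F(\phi_g)\,\ind_{\{\max g_i\le K\}}\,\rho_n(dg)\ \ge\ \E\big[F(\phi_{g^*})\,e^{R_n+R'_n}\,\ind_{\mathcal A}\big].
\end{equation}

By Lemma \ref{lem:poly}(i) and shift invariance, the left-hand side is the mean of
\[
\frac{\sin\alpha}{\alpha}\,F(\phi_g)\exp\Big(\frac{2\alpha^2}{\sigma^2}\int_0^1(\phi_g'^2-1)\Big)\ind_{\{\sup\phi'_g\le K\}}
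\]
for $g$ uniform on $\Sigma_n$. This is a bounded upper semicontinuous function of $(\phi_g,\phi_g')$. By Lemma \ref{lem:poly}(iii), the upper limit of the left-hand side of \eqref{eq:key} is at most $\int F\,d\P_\alpha$.

By Lemmas \ref{lem:close} and \ref{lem:errors}, the right-hand side of \eqref{eq:key} is at least
\[
e^{-C_1\eta^{1/4}}\Big(\E\big[F(E^\alpha_{h_n})\ind_{\{\sup h_n\le D\}}\big]-C_1\eta^{1/2}\Big)-o(1).
\]
By Lemma \ref{lem:tree}(i) and Lemma \ref{lem:cont}, the pair $(E^\alpha_{h_n},\sup h_n)$ converges in distribution to $(E^\alpha_{\sigma\me},\sup\sigma\me)$. Letting $n\to\infty$ and then $\eta\to0$, we obtain
\[
\E\big[F(E^\alpha_{\sigma\me})\ind_{\{\sup\sigma\me<D\}}\big]\le\int F\,d\P_\alpha .
\]
Letting $D\to\infty$ gives \eqref{eq:goal}.
\end{proof}

\subsection{The disk}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $h$ be an excursion, and let $0<t_1<\dots<t_4<1$. Take $0<\eps<\min_{[t_1,t_4]}h$, and let $\alpha\uparrow\pi$. By \eqref{eq:cr}, Lemma \ref{lem:cont} applied to $(h-\eps)_+$, and Proposition \ref{prop:base},
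\[
\big[E_h^\alpha(t_1),\dots,E^\alpha_h(t_4)\big]_\alpha\longrightarrow\big[\Eq(h)(t_1),\dots,\Eq(h)(t_4)\big]_\pi .
\]
Since $E^\alpha_h(t)\ge t$, the four points on the left belong to $[t_1,1]$. The ratio $\sin(\alpha x)/\sin(\pi x)$ tends to $1$ uniformly on $(0,1-t_1]$. We may therefore replace $[\,\cdot\,]_\alpha$ by $[\,\cdot\,]_\pi$ on the left. This shows that the class of $E^\alpha_h$ modulo $G$ converges to $\Eq(h)$.

We apply this to $h=\sigma\me$, and we precompose with the rotation $t\mapsto t+U$. By Theorem \ref{thm:orbits} and Lemma \ref{lem:limit}, the class $\Eq(\sigma\me)(\cdot+U)$ has law $\M_\sigma$. Here we use the fact that the topologies of uniform and of $C^1$ convergence define the same Borel sets of $\Diff(\T)/G$.

Finally, let $\me_U(t)=d_\me(U,U+t)$, where the addition is modulo $1$. Then $\Eq(\sigma\me)(\cdot+U)=\Eq(\sigma\me_U)$, because $\Eq$ commutes with rotations. By the invariance of the Brownian tree under uniform re-rooting \cite{Ald91}, $\me_U$ has the same law as $\me$. This completes the proof.
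\end{proof}

\section{Convergence of earthquakes along random dissections}\label{sec:diss}

We now return to the model of \cite{Kor14}. Let $\mu$ be a probability distribution on the nonnegative integers with mean $1$ and $\mu_1=0$, in the domain of attraction of a stable law of index $\theta\in(1,2]$. Let $\mathfrak l_n$ be a random dissection of the regular $(n+1)$-gon, chosen with probability proportional to the product of $\mu_{\deg(F)-1}$ over its faces $F$. We only consider those $n$ for which this makes sense.

For $t\in\T$, let $\Delta_n(t)$ be the number of diagonals of $\mathfrak l_n$ that separate $t$ from the side with ends $n/(n+1)$ and $1$. For $\lambda>0$, the map $E^\pi_{\lambda\Delta_n}$ is the earthquake that shears each diagonal by $\lambda$. It is a piecewise M\"obius map, and we denote its class modulo $G$ by $\Eq(\mathfrak l_n,\lambda)$.

For $\theta<2$, let $H^{(\theta)}$ be the normalized excursion of the $\theta$-stable height process \cite{DLG}. By \cite[Theorem 4.5]{Kor14}, $\Lam(H^{(\theta)})$ is the $\theta$-stable lamination. We set $H^{(2)}=\me$.

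\begin{thm}\label{thm:diss}
There is a sequence $\lambda_n=n^{-1+1/\theta+o(1)}$ such that, for every $\sigma>0$,
\[
\Eq(\mathfrak l_n,\sigma\lambda_n)\ \mathop{\longrightarrow}^{(d)}_{n\to\infty}\ \Eq(\sigma H^{(\theta)}).
\]
\begin{enumerate}
\item[(i)] If $\theta=2$, the limit has law $\M_\sigma$. If $\mu$ has finite variance, one may take $\lambda_n=\frac12\sqrt{\mu_0\operatorname{Var}(\mu)/n}$. In particular, $\lambda_n=1/\sqrt{8n}$ for uniform triangulations.
\item[(ii)] If $\theta<2$, the limit is almost surely a class of diffeomorphisms that are $C^{1+\beta}$ for every $\beta<1-1/\theta$, and its earthquake lamination is the $\theta$-stable lamination.
\end{enumerate}
\end{thm}

\begin{proof}
The dual tree of $\mathfrak l_n$ is a Galton--Watson tree with offspring distribution $\mu$, conditioned to have $n$ leaves \cite[Proposition 1.4]{Kor14}. By the invariance principle of \cite{Kor12}, there is a sequence $\lambda_n$ as in the statement such that $\lambda_n$ times the height function of this tree, with time rescaled to $[0,1]$, converges uniformly in distribution to $H^{(\theta)}$. (As noted in \cite{Kor12}, the aperiodicity assumed there is not essential.) Moreover, the leaves are asymptotically equally spaced in the lexicographical order \cite[Theorem 3.3]{Kor14}.

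On the $i$th side of the polygon, $\Delta_n$ is the height of the $i$th leaf minus one. At the vertex between two sides, it is the height of the last common ancestor of the two corresponding leaves. This is one less than a value taken by the height function between these leaves. Hence $\lambda_n\Delta_n\to H^{(\theta)}$ uniformly, and we may assume that this convergence holds almost surely.

Put $h=\sigma H^{(\theta)}$. Given $0<t_1<\dots<t_4<1$, take $0<\eps<\min_{[t_1,t_4]}h$. For $n$ large, the $t_i$ lie in one component of $\{\sigma\lambda_n\Delta_n>\eps\}$, and $(\sigma\lambda_n\Delta_n-\eps)_+$ vanishes on a fixed neighborhood of $0$. By \eqref{eq:cr}, Lemma \ref{lem:cont} and Proposition \ref{prop:base}, the cross-ratio of the images of the $t_i$ converges to the one given by $\Eq(h)$. This proves the convergence.

Assertion (i) follows from Theorem \ref{thm:main}. The function $H^{(\theta)}$ is H\"older continuous with any exponent $\beta<1-1/\theta$ \cite[Theorem 1.4.4]{DLG}, and so is $h^o$. Assertion (ii) then follows from Proposition \ref{prop:reg} and Thurston's theorem.
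\end{proof}

\section{The Brownian triangulation coded by a Gaussian series}\label{sec:gauss}

In this section we study the regime $\sigma\to0$, in which earthquakes become linear. The \emph{convex envelope} of a continuous function $f$ on the circle is the largest convex function on the closed unit disk that is at most $f$ on the circle. Its \emph{bending set} is the set of all points of the open disk $\D$ that have no neighborhood on which the envelope is affine.

\begin{thm}\label{thm:gauss}
The bending set of the convex envelope of the Gaussian series \eqref{eq:series} has the same distribution as $\Lam(\me)\cap\D$.
\end{thm}

\begin{proof}
For $\alpha\in[\pi/2,\pi)$, let $X_\ell$ be the fields associated with $h=\me$, and put $f^\alpha=\int_0^\infty X_\ell\,d\ell$. Since the $X_\ell$ are uniformly Lipschitz, we have $E^\alpha_{\sigma\me}(t)=t+\sigma f^\alpha(t)+O(\sigma^2)$ uniformly in $t$, as $\sigma\to0$.

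\emph{Step} 1: \emph{the law of $f^\alpha$.} In \eqref{eq:MS}, write $\xi=\sigma B$. As $\sigma\to0$, the function $(\phi'-1)/\sigma$ converges uniformly to
\[
\bar B(t)=B(t)-\int_0^1B=\sum_{k\ge1}\frac{\sqrt2}{2\pi k}\big(N_k\cos2\pi kt+N'_k\sin2\pi kt\big),
\]
where the $N_k,N'_k$ are independent standard Gaussian variables. The density in (S1) converges to $\frac{\sin\alpha}\alpha\exp(2\alpha^2\int\bar B^2)$, whose mean is
\[
\frac{\sin\alpha}\alpha\prod_{k\ge1}\Big(1-\frac{\alpha^2}{\pi^2k^2}\Big)^{-1}=1 .
\]
By Scheff\'e's lemma, the convergence of the densities holds in $L^1$. The limiting density multiplies the variance of $N_k$ and $N_k'$ by $(1-\alpha^2/(\pi k)^2)^{-1}$. Theorem \ref{thm:orbits} now shows that the sine and cosine coefficients of $f^\alpha(\cdot+U)$ of order $k\ge1$ are independent centered Gaussian variables, with standard deviation
\begin{equation}\label{eq:sd}
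\frac{\sqrt2}{4\pi^2k\sqrt{k^2-\alpha^2/\pi^2}} .
\end{equation}

\emph{Step} 2: \emph{the limit $\alpha\uparrow\pi$.} Choose $\eps>0$ such that $\{\me>\ell\}$ has a component $J_\ell$ of length greater than $1/2$ for every $\ell\le\eps$. Let $\mathcal I_\ell$ be the family of all components of $\{\me>\ell\}$, in which $J_\ell$ is replaced by the complementary arc when $\ell\le\eps$. The lengths of all these arcs are bounded away from $1$. With $\alpha=\pi$, we set
\[
f^*=\int_0^\infty\sum_{I\in\mathcal I_\ell}V_I\,d\ell .
\]
We claim that the Fourier coefficients of $f^\alpha$ of order $k\geq2$ converge to those of $f^*$.

Only the arcs $J=J_\ell=(a,b)$ with $0<\ell\le\eps$ require an argument. On $[0,1]$, write $V_J=\widehat V_J-\widehat V_J\ind_{J^c}$. The term $-\widehat V_J\ind_{J^c}$ is bounded uniformly in $\ell$ and $\alpha$, because $\s(b-a)$ is at least a constant times $1-(b-a)$. By \eqref{eq:compl}, it converges to the field of the complementary arc. The other term is
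\begin{equation}\label{eq:affine}
\widehat V_J(t)=\frac{\cos(\alpha(2t-a-b))-\cos(\alpha(b-a))}{2\alpha\sin(\alpha(b-a))} .
\end{equation}
Its Fourier coefficients of order $k\ge2$ are $O\big((\pi-\alpha)/\sin(\alpha(b-a))\big)$. This quantity is bounded, and it tends to $0$ for every $\ell>0$. The claim follows by dominated convergence.

By \eqref{eq:sd}, we conclude that $f^*(\cdot+U)$ is the sum of a function distributed as $\frac{\sqrt2}{4\pi^2}f$ and of a trigonometric polynomial of degree at most one. The latter is the restriction of an affine function to the circle, so it has no effect on the bending set.

\emph{Step} 3: \emph{the convex envelope of $f^*$.} When $\alpha=\pi$, formula \eqref{eq:affine} shows that $V_I$ is the restriction to the circle of $(\mathcal A_I)_+$, where $\mathcal A_I$ is a nonzero affine function that vanishes on the chord joining the ends of $I$. The function
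\[
\mathcal F=\int_0^\infty\sum_{I\in\mathcal I_\ell}(\mathcal A_I)_+\,d\ell
\]
is convex on the closed disk and equals $f^*$ on the circle. Since chords do not cross, $\mathcal F$ is affine on every chord of $\Lam(\me)$ and on every complementary triangle. Each point of the disk belongs to one of these sets, whose extreme points lie on the circle. Hence $\mathcal F$ is the convex envelope of $f^*$, and its bending set is contained in $\Lam(\me)$.

Conversely, the local minima of $\me$ are distinct. So every chord of $\Lam(\me)$ is the limit of the chords of $I_\ell(t)$, for some $t$, as $\ell$ tends to some level from above or from below. A ball centered at an interior point of this chord is then crossed by the chord of an arc of $\mathcal I_\ell$, for a set of levels $\ell$ of positive measure. An integral of convex functions is affine on a ball only if almost all of them are. The bending set of $\mathcal F$ is therefore $\Lam(\me)\cap\D$. Since the law of $\Lam(\me)$ is invariant under rotations, the proof is complete.
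\end{proof}

\end{document}
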